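\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{{\bf 1}}
\newcommand{\cd}{\mathcal D}
\newcommand{\cg}{\mathcal G}
\newcommand{\cp}{\mathcal P}
\newcommand{\crr}{\mathcal R}
\newcommand{\ct}{\mathcal T}
\newcommand{\cu}{\mathcal U}
\newcommand{\compac}{\mathfrak K}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sT}{\mathsf T}
\newcommand{\bY}{\mathbf Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\large\textbf{A H\"ormander theorem for the rough heat equation}}
\end{center}
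\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small \noindent {\bf Abstract:} We study the law of a system of heat equations with non-linear multiplicative noise, without any ellipticity assumption. The noise is either a space-time white noise or a space-time fractional noise in the range $\frac32<2H_1+H_2\leq 2$, where the equation is understood through Deya's $K$-rough path. We prove that the solution has a smooth density wherever the elementary differentials of the vector fields span the state space. This condition is weaker than H\"ormander's, and a single noise can satisfy it in any dimension. For analytic vector fields the result is sharp: a density exists for every initial condition if and only if no proper affine subspace is invariant.}

\bigskip

\section{Introduction}

This paper is concerned with the law of the solution to the system
\begin{equation}\label{eq}
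\partial_t Y=\partial_x^2Y+\sum_{a=1}^qF_a(x,Y)\,\xi^a\ ,\qquad Y(0,\cdot)=\Psi\ ,\qquad t\in[0,T]\ ,\ x\in\R\ .
\end{equation}
Here $Y$ takes values in $\R^m$ and the $F_a$ are smooth bounded vector fields. The noise is either white in space and time, or equal to $\partial_t\partial_xB$ for a fractional sheet $B$ with Hurst indexes $H_1,H_2$.

In the fractional case, the equation was given a meaning by Deya \cite{De1,De2}. He constructed a $K$-rough path above the noise for $2H_1+H_2>\frac32$, to which Hairer's regularity structures \cite{Hai} can be applied. This construction does for \eqref{eq} what the work of Coutin and Qian \cite{CQ} does for ordinary differential equations. A major outcome of the latter theory was the extension of H\"ormander's theorem to fractional noises, by Cass and Friz \cite{CF} and by Cass, Hairer, Litterer and Tindel \cite{CHLT}. We prove the corresponding theorem for \eqref{eq}.

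For white noise, smooth densities are known for scalar equations \cite{BP,CHN} and for systems in which the vectors $F_a$ themselves span $\R^m$ \cite{DKN,ENu}. For singular equations, densities have been obtained in \cite{CFG,GL,Sch}, with the noise acting directly on the components that are observed. The H\"ormander theorems of \cite{MP,HM,GH} deal with another kind of degeneracy, namely equations driven by finitely many Brownian motions. We know of no bracket condition for \eqref{eq} that goes beyond ellipticity, even for white noise. The closest result in spirit is that of Nualart and Sanz \cite{NS} on hyperbolic equations driven by a Brownian sheet, where iterated covariant derivatives take the place of Lie brackets.

Our contribution has four parts.

\smallskip

$\bullet$ We identify the relevant vector fields. They are the \emph{elementary differentials}
$$F_a\ ,\quad DF_a[F_b]\ ,\quad D^2F_a[F_b,F_{b'}]\ ,\quad DF_a[DF_b[F_{b'}]]\ ,\quad\ldots$$
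indexed by rooted trees, as in \cite{But,Gub}. Theorem \ref{main} states that the law of $Y(t,x)$ has a smooth density on the set where they span $\R^m$. The same is true for joint laws at several points $x$.

\smallskip

$\bullet$ The condition is sharp. For analytic vector fields, the only obstruction to a smooth density is an invariant \emph{affine} subspace (Corollary \ref{coro}). Thus one scalar noise can produce a smooth density in any dimension, although the corresponding ordinary differential equation never leaves a curve.

\smallskip

$\bullet$ The proof does not use the Malliavin matrix, an inverse Jacobian or a Norris lemma. This matters because the linearised heat flow has no bounded inverse. We estimate the characteristic function directly, by perturbing the noise just before time $t$. The use of a short final time window goes back to \cite{FP,DR}. The estimate itself relies on Weyl differencing, as in the study of exponential sums for forms in many variables \cite{Bir}.

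\smallskip

$\bullet$ In the fractional case we need moment bounds, whereas \cite{De2} only provides a solution up to a possible explosion time. The a priori bounds of \cite{CFW,ES} concern scalar equations, and \cite{ES} rests on the comparison principle. We obtain the bounds for systems by a Gaussian chaining argument (Proposition \ref{global}).

\smallskip

The mechanism is as follows. If we add a smooth function to the noise in a small box below $(t,x)$, the $j$-th variation of $Y(t,x)$ is close to a sum over trees with $j$ vertices. Each tree contributes an elementary differential multiplied by a product of heat kernels. For an ordinary differential equation the corresponding kernels are indicator functions and satisfy many linear relations. Products of heat kernels satisfy none, so that each tree can be detected separately. Repeating the perturbation at many well-separated places then makes the characteristic function decay faster than any power.

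Two questions are left open. We do not study the additional directions that a drift could generate. Also, our condition is imposed at the point where the density is evaluated, and we do not treat the case where it only holds at the initial condition.

The paper is organized as follows. Section \ref{sec:main} introduces the condition and the two settings, and states the results. In Section \ref{sec:exp} we expand the perturbed solution over trees. Section \ref{sec:decay} turns this expansion into a bound on the characteristic function, which proves the main theorem. Section \ref{sec:global} contains the moment bounds, and Appendix \ref{app} two estimates on the stochastic convolution.

\section{Elementary differentials and main results}\label{sec:main}

\textbf{Notations.} We write $G$ for the heat kernel, extended by $0$ to non-positive times, $P_t$ for the heat semigroup and $*$ for space-time convolution. For $z=(t,x)$ we set $|z|=|t|^{1/2}+|x|$. For $f:\R\to\R^m$ we set
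$$\osc_rf:=\sup_{|x-y|\leq r}|f(x)-f(y)|\ .$$
The scales $r$ and $R$ range over $\{4^{-k},\,k\geq1\}$. A family of events indexed by $r$ has \emph{overwhelming probability} if the complements have probability $O(r^A)$ for every $A$.

Throughout, $\Psi\in L^\infty(\R;\R^m)$. The maps $F_a:\R\times\R^m\to\R^m$ are smooth and bounded together with all their derivatives. As in \cite{De2}, they vanish for $x$ outside a compact set $\compac$. The symbol $D$ denotes differentiation in the second variable, and $Fh:=\sum_aF_ah^a$ for $h\in\R^q$.

\begin{definition}
Let $\tau$ be a rooted tree whose vertices carry colours in $\{1,\ldots,q\}$, and let $|\tau|$ be its number of vertices. If the root has colour $a$ and its children carry the subtrees $\tau_1,\ldots,\tau_k$ (with $k\geq0$), the \emph{elementary differential} of $\tau$ is
$$\Upsilon_\tau:=D^kF_a[\Upsilon_{\tau_1},\ldots,\Upsilon_{\tau_k}]\ .$$
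For $x\in\R$, we denote by $\cu_x$ the open set of points $p\in\R^m$ such that the vectors $\Upsilon_\tau(x,p)$ span $\R^m$.
\end{definition}

\begin{lemma}\label{lem:analytic}
Assume that the maps $F_a(x,\cdot)$ are real analytic. Then the span of the $\Upsilon_\tau(x,p)$ is the smallest linear subspace $E$ such that $F_a(x,p+E)\subset E$ for every $a$.
\end{lemma}

\begin{proof}
If $E$ has this property, then $D^kF_a(x,p)$ maps $E^k$ into $E$. By induction, $E$ contains every $\Upsilon_\tau(x,p)$. Conversely, let $E$ be the span. By definition $D^kF_a(x,p)$ maps $E^k$ into $E$ for all $k\geq0$, so $F_a(x,p+E)\subset E$ by analyticity.
\end{proof}

\subsection{The solution and its perturbations}\label{subsec:sol}
We work in one of the following two settings.

\smallskip

\noindent
\textbf{(W)} The $\xi^a$ are independent space-time white noises, and $Y$ is the mild solution of \eqref{eq} in the It\^o sense \cite{Wal}.

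\smallskip

\noindent
\textbf{(F)} One has $q=1$ and $\xi=\partial_t\partial_xB$, with $(H_1,H_2)\in(0,1)^2$ and $\frac32<2H_1+H_2\leq2$. The equation is driven by the $K$-rough path of \cite{De2}.

\smallskip

Let us recall what (F) means. Fix $\alpha$ with $-\frac32<\alpha<\min(-\frac43,2H_1+H_2-3)$, and let $\xi^n$ be the truncation of $\xi$ to the frequencies in $[-4^n,4^n]\times[-2^n,2^n]$. By \cite[Theorem 2.16]{De2}, the renormalised canonical $K$-rough paths above $\xi^n$ converge almost surely to a $K$-rough path $\widehat{\mathbf B}=(\widehat{\mathbf B}^{\mathbf 1},\widehat{\mathbf B}^{\mathbf 2},\widehat{\mathbf B}^{\mathbf{3.1}},\widehat{\mathbf B}^{\mathbf{3.2}})$ of order $\alpha$. The proof of that theorem shows that the local norms of $\widehat{\mathbf B}$ have moments of all orders. The same is therefore true of
$$\Lambda:=1+\|\widehat{\mathbf B}^{\mathbf 1}\|_\alpha+\|\widehat{\mathbf B}^{\mathbf 2}\|_{2\alpha+2}^{1/2}+\|\widehat{\mathbf B}^{\mathbf{3.1}}\|_{3\alpha+4}^{1/3}+\|\widehat{\mathbf B}^{\mathbf{3.2}}\|_{3\alpha+4}^{1/3}\ ,$$
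where the norms are taken on a fixed, sufficiently large compact set.

The proof of \cite[Proposition 2.14]{De2} turns $\widehat{\mathbf B}$ into a model in the sense of \cite{Hai}. The model involves the noise only, so it can be used for any $m$. By \cite[Section 7]{Hai} we obtain a maximal solution $Y$. Up to its explosion time, it is the limit of the classical solutions of
\begin{equation}\label{approx}
\partial_tY^n=\partial_x^2Y^n+F(x,Y^n)\,\xi^n-c_n\,DF[F](x,Y^n)\ ,
\end{equation}
where $c_n$ are the renormalisation constants of \cite{De2} (see \cite{BCCH} for renormalised systems in general). We fix
$$\kappa\in\big(\tfrac12,\alpha+2\big)\ ,\qquad c:=\tfrac14\big(\kappa-\tfrac12\big)\ .$$
In the setting (W) we put $c:=\frac18$.

For $h\in C_c^\infty(\R^2;\R^q)$, let $Y^h$ be the solution of \eqref{eq} with the additional drift $F(x,Y)h$. We need two facts about $h$. First, $h$ belongs to the Cameron--Martin space of $\xi$, and
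\begin{equation}\label{CM}
\|h\|_{\rm CM}\lesssim\|h\|_{C^2}
\end{equation}
for $h$ supported in a fixed compact set. Indeed, $\|h\|^2_{\rm CM}$ is a multiple of $\int|\hat h(\omega)|^2|\omega_0|^{2H_1-1}|\omega_1|^{2H_2-1}d\omega$, with $H_1=H_2=\frac12$ in (W). Second, if we regard the solutions as functions of the noise, then almost surely
\begin{equation}\label{shift}
Y(\xi+h)=Y^h(\xi)
\end{equation}
as long as the right-hand side exists. In (W) this is a consequence of Girsanov's theorem and uniqueness. In (F), the function $Y^n(\xi+h)$ solves \eqref{approx} with the additional drift $Fh^n$, where the truncation $h^n$ of $h$ converges uniformly to $h$. Hence it converges to $Y^h(\xi)$, by continuity of the solution map. It also converges to $Y(\xi+h)$, by quasi-invariance.

Given functions $h_l$ indexed by a finite set, and a vector $\theta$, we write $h_\theta:=\sum_l\theta_lh_l$ and $Y^\theta:=Y^{h_\theta}$.

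In (F), let $J=[s,s']$ and let $H$ be a $C^2$ function on $J\times\R$ that vanishes for $x\notin\compac$. We set
$$\cg_J[H]:=\int_JP_{s'-u}\big(H(u,\cdot)\,\xi(u,\cdot)\big)\,du\ ,$$
where the product is a classical product of distributions. The next lemma contains all that we use from regularity structures.

\begin{lemma}[Short-time estimates]\label{lem:short}
Consider the setting (F) and let $M\geq1$. There is $\varrho_0>0$ with the following property. Let $s\in[0,T]$ and $\delta\in(0,1]$ satisfy $\varrho:=\Lambda\delta^{\kappa/2}\leq\varrho_0$. Assume that $Y$ exists up to time $s$ and that $f:=Y(s)$ satisfies $\osc_{\sqrt\delta}f\leq M$. Set $J:=[s,s+\delta]$ and $w(u):=P_{u-s}f$.

\noindent
$(i)$ The solution exists on $J$, and $\|Y-w\|_{L^\infty(J\times\R)}\lesssim\varrho$.

\noindent
$(ii)$ Let $\tilde f\in C_b^\infty$ satisfy $\|f-\tilde f\|_\infty\leq1$, and set $\tilde w(u):=P_{u-s}\tilde f$. Then
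$$\big\|Y(s+\delta)-P_\delta f-\cg_J[F(\cdot,\tilde w)]\big\|_\infty\lesssim\varrho\,\big(\varrho+\|f-\tilde f\|_\infty\big)\ .$$

\noindent
$(iii)$ Let $(h_l)$ be a finite family of test functions supported in $J\times\R$ and bounded by $1/\delta$. For $\sum_l|\theta_l|\leq\varrho_0$, the solution $Y^\theta$ exists on $J$, depends smoothly on $\theta$ in $L^\infty(J\times\R)$, and
$$Y^\theta=w+G*\big(F(\cdot,Y^\theta)h_\theta\big)+E^\theta\ ,\qquad\|\partial_\theta^iE^\theta\|_{L^\infty(J\times\R)}\lesssim_i\varrho\quad(i\geq0)\ .$$
The constants are deterministic, and depend on $f$ only through $M$.
\end{lemma}

\begin{proof}
Dividing the components of order $i$ of $\widehat{\mathbf B}$ by $\Lambda^i$ gives a $K$-rough path whose norms are at most one. We use the corresponding model and put a factor $\Lambda$ in front of the noise term, which does not change $Y$.

Let $\cd$ be the space $\cd^{3/2,0}$ of function-like modelled distributions \cite[Definition 6.2]{Hai}, taken over the product of $J$ and the unit neighbourhood of $\compac$, with the singularity at time $s$. Let $\Xi$ be the noise symbol, $\cp$ the abstract heat convolution started at time $s$, and $\crr$ the reconstruction operator. We use the following two results.

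(a) If $V\in\cd$ vanishes for $x\notin\compac$, then $\|\cp(V\Xi)\|_\cd\lesssim\delta^{\kappa/2}\|V\|_\cd$. This follows from \cite[Proposition 6.12, Theorem 7.1 and Lemma 7.3]{Hai}, since $\frac32+\alpha>0$ and $\kappa<\alpha+2$. By the maximum principle outside $\compac$, the same bound holds for $\crr\cp(V\Xi)$ in $L^\infty(J\times\R)$.

(b) The space $\cd$ is an algebra, and composition with a smooth function is Lipschitz on its bounded sets \cite[Propositions 6.12 and 6.13]{Hai}. By Taylor's formula, composition is then a smooth map, whose derivatives are bounded on bounded sets.

Let $\ct g$ denote the first-order Taylor lift of a function $g$. The usual heat kernel bounds give
$$\|\ct P_{\cdot-s}g\|_\cd\lesssim\|g\|_\infty\ ,\qquad\|\ct(G*g)\|_\cd\lesssim\delta\|g\|_\infty\ ,$$
where in the second bound $g$ is supported in $J\times\R$. The element $W:=\ct w$ may be large, but the norm of $\cd$ only compares points at distance $O(\sqrt\delta)$. Within such a distance of a point $x_0$, the norm of $W-f(x_0)\1$ is $O(M)$, and $F(\cdot,f(x_0)+\cdot)$ obeys the same bounds as $F$. Hence, on each ball of $\cd$, the map $V\mapsto F(\cdot,W+V)$ and its derivatives have bounds that depend on $f$ only through $M$.

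We have $Y^\theta=w+\crr V$, where $V$ solves
$$V=\Lambda\,\cp\big(F(\cdot,W+V)\,\Xi\big)+\ct\Big(G*\big(F(\cdot,w+\crr V)h_\theta\big)\Big)\ .$$
For $\varrho_0$ small, the right-hand side is a uniform contraction of the unit ball, and it is smooth in $(V,\theta)$. So $V$ exists and is smooth in $\theta$, with bounded derivatives. Applying (a) to $E^\theta:=\Lambda\crr\cp(F(\cdot,W+V)\Xi)$ and to its derivatives gives $(iii)$.

For $\theta=0$ we have $\|V\|_\cd\lesssim\varrho$, which gives $(i)$. Finally,
$$\|F(\cdot,W+V)-F(\cdot,\ct\tilde w)\|_\cd\lesssim\varrho+\|f-\tilde f\|_\infty\ ,$$
and $\Lambda\crr\cp(F(\cdot,\ct\tilde w)\Xi)$ equals $\cg_J[F(\cdot,\tilde w)]$ at time $s+\delta$. One more application of (a) gives $(ii)$.
\end{proof}

\subsection{Main results}
We first record that, in (F), the solution is global.

\begin{proposition}[Moment bounds]\label{global}
In the setting (F), the following holds with overwhelming probability as $r\to0$: the solution exists on $[0,T]$, and
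\begin{equation}\label{apriori}
\sup_{0\leq t\leq T}\|Y(t)\|_\infty\leq r^{-1}\ ,\qquad\sup_{r\leq t\leq T}\osc_rY(t)\lesssim r^c\ .
\end{equation}
In particular, almost surely there is no explosion, and $\|Y\|_{L^\infty([0,T]\times\R)}$ has moments of all orders.
\end{proposition}

\begin{theorem}[Smooth densities]\label{main}
Consider either of the settings (W) and (F). Let $t\in(0,T]$ and let $x_1,\ldots,x_d$ be distinct points. Then the law of
$$\bY:=\big(Y(t,x_1),\ldots,Y(t,x_d)\big)\ ,$$
restricted to the open set $\cu_{x_1}\times\cdots\times\cu_{x_d}$, has a $C^\infty$ density.
\end{theorem}

\begin{remark}
The fields $\Upsilon_\tau$ span a space that is stable under $(V,W)\mapsto DW[V]$, because this operation grafts one tree onto the vertices of another. So this space contains all the Lie brackets of the $F_a$. The theorem therefore applies under the classical H\"ormander condition on $F_1,\ldots,F_q$.
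\end{remark}

\begin{corollary}[Analytic vector fields]\label{coro}
Let $F_a(x,y)=\rho(x)f_a(y)$, where the $f_a$ are real analytic, and let $O:=\{\rho\neq0\}$. The following assertions are equivalent.

\noindent
$(i)$ There is no affine subspace $p+E\neq\R^m$ such that $f_a(p+E)\subset E$ for every $a$.

\noindent
$(ii)$ For every $\Psi$, every $t\in(0,T]$ and all distinct $x_1,\ldots,x_d\in O$, the vector $\bY$ has a $C^\infty$ density on $\R^{md}$.

\noindent
$(iii)$ There exist $t\in(0,T]$ and $x\in\R$ such that the law of $Y(t,x)$ is absolutely continuous for every constant $\Psi$.

\noindent
Here we assume that $O$ is not empty.
\end{corollary}

\begin{proof}
Under $(i)$, Lemma \ref{lem:analytic} gives $\cu_x=\R^m$ for $x\in O$, so $(ii)$ follows from Theorem \ref{main}. Clearly $(ii)$ implies $(iii)$. Suppose now that $(i)$ fails for some $p+E$, and take $\Psi\equiv p$. The equation can be solved with values in $p+E$, so by uniqueness $Y$ stays in this Lebesgue-null set, and $(iii)$ fails.
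\end{proof}

\begin{remark}
Take $q=1$ and $f(y)=\big(1,\cos y_1,\cos2y_1,\ldots,\cos(m-1)y_1\big)$. If $f(p+E)\subset E$, then $E$ contains $f(p)$, so $y_1$ takes every real value on $p+E$. Hence $E$ contains the whole range of $f$, and $E=\R^m$. This system has a smooth density for every $m$, although it is driven by a single noise and all its Lie brackets vanish.
\end{remark}

The rest of the paper is devoted to the proofs. Sections \ref{sec:exp} and \ref{sec:decay} establish Theorem \ref{main}, taking Proposition \ref{global} for granted. That proposition is proved independently in Section \ref{sec:global}.

\section{Tree expansion of the perturbed solution}\label{sec:exp}

We fix $t$ and $x_1,\ldots,x_d$ as in Theorem \ref{main}. The proof of the theorem has two steps:

\smallskip

\noindent
$(i)$ compute the derivatives of $\bY$ in the direction of perturbations supported just below $(t,x_1)$, up to an error that is polynomially small in the size of their support;

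\smallskip

\noindent
$(ii)$ choose perturbations for which one of these derivatives is almost a diagonal tensor of large rank, and deduce that the characteristic function of $\bY$ is small.

\smallskip

This section carries out the first step. Let $\mathbb T_j$ be the set of rooted trees with vertex set $\{1,\ldots,j\}$. For $\sT\in\mathbb T_j$ we write $o$ for the root and $\hat v$ for the parent of a vertex $v$, and we set
$$G_\sT(z_1,\ldots,z_j):=\prod_{v\neq o}G(z_{\hat v}-z_v)\ .$$
For scalar test functions $g=(g_1,\ldots,g_j)$, we define
$$I_\sT(g)(z):=\int G(z-z_o)\,G_\sT(z_1,\ldots,z_j)\prod_{l=1}^jg_l(z_l)\,dz_l\ ,\qquad m_\sT(g):=\int G_\sT(z_1,\ldots,z_j)\prod_{l=1}^jg_l(z_l)\,dz_l\ .$$
Given colours $a=(a_1,\ldots,a_j)$, we write $\Upsilon_{\sT,a}$ for the elementary differential of the corresponding coloured tree. Finally, $(\mathbf e_a)$ denotes the canonical basis of $\R^q$.

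\begin{proposition}\label{prop:exp}
Let $Q:=(t-R^2,t)\times(x_1-2R,x_1+2R)$ and $p:=Y(t-R^2,x_1)$. Fix an integer $\nu$ and a finite index set. For each index $l$, let $h_l=\mathsf h_l\,\mathbf e_{a_l}$, where $\mathsf h_l\in C_c^\infty(Q)$ may depend on $R$ and satisfies $|\mathsf h_l|\leq R^{-2}$. Then the following holds with overwhelming probability as $R\to0$.

On the ball $|\theta|\leq R$, the map $\theta\mapsto\bY^\theta:=(Y^\theta(t,x_i))_{i\leq d}$ is of class $C^\nu$, its derivatives of orders $1,\ldots,\nu$ are $O(1)$, and $|Y^\theta(t,x_1)-p|\lesssim R^c$. Moreover, for $j\leq\nu$, distinct indices $l_1,\ldots,l_j$ and $a=(a_{l_1},\ldots,a_{l_j})$,
\begin{equation}\label{trees}
\partial_{\theta_{l_1}}\cdots\partial_{\theta_{l_j}}Y^\theta(t,x_i)=\sum_{\sT\in\mathbb T_j}\Upsilon_{\sT,a}(x_1,p)\,I_\sT(\mathsf h_{l_1},\ldots,\mathsf h_{l_j})(t,x_i)+O(R^c)\ .
\end{equation}
All the constants are deterministic.
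\end{proposition}

\begin{proof}
Set $s:=t-R^2$, $w(u):=P_{u-s}Y(s)$ and $Q':=\overline Q\cup\{(t,x_1),\ldots,(t,x_d)\}$.

\smallskip

\noindent
\textbf{Step 1.} We claim that, with overwhelming probability, $Y^\theta$ is $C^\nu$ in $\theta$, one has $|w-p|\lesssim R^c$ on $\overline Q$, and
\begin{equation}\label{mild}
Y^\theta=w+G*\big(F(\cdot,Y^\theta)h_\theta\big)+E^\theta\ ,\qquad\sup_{|\theta|\leq R}\ \sup_{Q'}|\partial_\theta^iE^\theta|\lesssim R^c\quad(0\leq i\leq\nu)\ .
\end{equation}

In (F), Proposition \ref{global} and the moments of $\Lambda$ show that $\osc_RY(s)\lesssim R^c$ and $\Lambda R^\kappa\leq R^{1/2}$ with overwhelming probability. The first bound controls $w-p$, and Lemma \ref{lem:short}$(iii)$ with $\delta=R^2$ gives \eqref{mild}.

In (W), $E^\theta$ is the stochastic convolution of $F(\cdot,Y^\theta)$ started at time $s$. Rescale parabolically by $R$. The time window becomes $[0,1]$, the drift has bounded coefficients and derivatives, and the noise is multiplied by $R^{1/2}$. The solution is smooth in the parameter $\theta$, and its derivatives solve linear equations with zero initial data. By the Burkholder and Gronwall inequalities, they are bounded in every $L^k(\Omega)$, uniformly in $R$. Burkholder's inequality then bounds $\partial_\theta^iE^\theta$ by $CR^{1/2}$ in $L^k(\Omega)$, and its increments over a rescaled distance $\varepsilon$ by $CR^{1/2}\varepsilon^{1/2}$. By Kolmogorov's criterion, and the Sobolev embedding in $\theta$, the supremum in \eqref{mild} is $O(R^{1/2})$ in every $L^k(\Omega)$. The bound $\|Y(s,x)-Y(s,y)\|_{L^k}\lesssim|x-y|^{1/2}$, valid for $s\geq t/2$, gives the same estimate for $\sup_{\overline Q}|w-p|$. Markov's inequality proves the claim.

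\smallskip

\noindent
\textbf{Step 2.} We have $G*|\mathsf h_l|\leq1$ and $G*|h_\theta|\lesssim R$ up to time $t$. Hence \eqref{mild} gives $|Y^\theta-p|\lesssim R^c$ on $\overline Q$. For a non-empty list $I$ of indices, let $\partial_I$ be the corresponding derivative in $\theta$. Then
\begin{equation}\label{recursion}
\partial_IY^\theta=\sum_{l\in I}G*\Big(\mathsf h_l\,\partial_{I\setminus l}\big[F_{a_l}(\cdot,Y^\theta)\big]\Big)+G*\Big(\partial_I\big[F(\cdot,Y^\theta)\big]h_\theta\Big)+\partial_IE^\theta\ .
\end{equation}
The right-hand side only involves $Y^\theta$ on $Q$. The derivative $\partial_IY^\theta$ enters it only through the second term, with a factor $O(R)$, and can be absorbed. By induction on $|I|$, all the derivatives of order at most $\nu$ are $O(1)$ on $Q'$. The last two terms in \eqref{recursion} are therefore $O(R^c)$.

In the first term, Fa\`a di Bruno's formula gives, on $Q$,
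$$\partial_{I\setminus l}\big[F_{a_l}(\cdot,Y^\theta)\big]=\sum_{\{I_1,\ldots,I_k\}}D^kF_{a_l}(x_1,p)\big[\partial_{I_1}Y^\theta,\ldots,\partial_{I_k}Y^\theta\big]+O(R^c)\ ,$$
where the sum runs over the partitions of $I\setminus l$. A rooted tree on $I$ consists of a root $l$, a partition of $I\setminus l$, and a rooted tree on each block. So \eqref{trees} follows by induction, at every point of $Q'$.
\end{proof}

The next lemma has no analogue for ordinary differential equations.

\begin{lemma}\label{lem:indep}
For each $j$, the multilinear forms $m_\sT$, $\sT\in\mathbb T_j$, are linearly independent on $C_c^\infty((0,1)\times(-1,1))^j$.
\end{lemma}

\begin{proof}
Suppose that $\sum_\sT c_\sT m_\sT=0$. Then $\sum_\sT c_\sT G_\sT$ vanishes almost everywhere on $((0,1)\times(-1,1))^j$, and by continuity it vanishes wherever the $j$ times are distinct.

Fix $\sT_0$, and choose distinct times such that every vertex precedes its parent in $\sT_0$. For these times, $G_\sT$ vanishes unless every vertex precedes its parent in $\sT$. Such a tree is determined by its set of unoriented edges. For such a tree, $G_\sT$ is a positive multiple of $e^{-\mathsf q_\sT}$, where $\mathsf q_\sT$ is a quadratic form in the space variables. The coefficient of $x_vx_{v'}$ in $\mathsf q_\sT$ is non-zero exactly when $\{v,v'\}$ is an edge. These quadratic forms are thus pairwise distinct. Restricting to a generic line through the origin, we get a linear relation between Gaussians with distinct variances. Hence $c_{\sT_0}=0$.
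\end{proof}

\section{Decay of the characteristic function}\label{sec:decay}

The second step of the strategy leads to the following estimate.

\begin{proposition}\label{prop:decay}
Let $\chi\in C_c^\infty(\cu_{x_1}\times\cdots\times\cu_{x_d})$. For every $A>0$ and all $\zeta\in\R^{md}$ with $|\zeta|\geq1$,
$$\big|\E\big[\chi(\bY)\,e^{i\zeta\cdot\bY}\big]\big|\lesssim|\zeta|^{-A}\ .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prop:decay} and Fourier inversion, the product of $\chi$ and the law of $\bY$ has a $C^\infty$ density. Since $\chi$ is arbitrary, the theorem follows.
\end{proof}

The rest of this section proves Proposition \ref{prop:decay}. We begin with a finite-dimensional bound.

\subsection{An oscillatory integral}

\begin{lemma}\label{lem:osc}
Fix integers $j,N\geq1$ and set $\nu:=N+j+1$. Let $0<\sigma\leq\eta\leq1$ and $\lambda\geq\sigma^{-2j-3}$. Let $\theta=(\theta_{l,k})_{l\leq j,\,k\leq N}$ have independent $\mathcal N(0,\sigma^2)$ entries. Let $\psi$ and $\beta$ be real $C^\nu$ functions on an open convex set $\mathcal O\subset\R^{jN}$, with $\beta$ compactly supported in $\mathcal O$. Assume that
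$$|\partial^i\psi|\leq C\quad(1\leq i\leq\nu)\ ,\qquad|\partial^i\beta|\leq C\sigma^{-i}\quad(0\leq i\leq\nu)\ .$$
Assume also that there are constants $\mathfrak a_1,\ldots,\mathfrak a_N$, with $|\mathfrak a_k|\geq\eta^{1/2}$, such that on $\mathcal O$
\begin{equation}\label{diag}
\big|\partial_{\theta_{1,k_1}}\cdots\partial_{\theta_{j,k_j}}\psi-\mathfrak a_{k_1}\1_{\{k_1=\cdots=k_j\}}\big|\leq C\eta\qquad\text{for all }k_1,\ldots,k_j\ .
\end{equation}
Then $\big|\E[\beta(\theta)e^{i\lambda\psi(\theta)}]\big|\lesssim\eta^{N/(j2^{j+2})}$, with a constant depending only on $j$, $N$ and $C$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Write $\theta_l:=(\theta_{l,k})_{k\leq N}$, and let $\theta_l^0,\theta_l^1$ be independent copies of $\theta_l$ for $l<j$. For $\epsilon\in\{0,1\}^{j-1}$, put $\theta^\epsilon:=(\theta_1^{\epsilon_1},\ldots,\theta_{j-1}^{\epsilon_{j-1}},\theta_j)$. Applying the Cauchy--Schwarz inequality $j-1$ times, we get
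\begin{equation}\label{box}
\big|\E[\beta e^{i\lambda\psi}]\big|^{2^{j-1}}\leq\E\Big|\E_{\theta_j}\Big[e^{i\lambda\Phi}\prod_\epsilon\beta(\theta^\epsilon)\Big]\Big|\ ,\qquad\Phi:=\sum_\epsilon(-1)^{|\epsilon|}\psi(\theta^\epsilon)\ ,
\end{equation}
where $\E_{\theta_j}$ integrates over $\theta_j$ only.

Let $v_l:=\theta_l^0-\theta_l^1$. Consider the event on which
\begin{itemize}
\item $|v_{l,k}|\leq\sigma\eta^{-1/(8j)}$ for all $l<j$ and all $k$;
\item there is a $k$ such that $|v_{l,k}|\geq\sigma\eta^{1/(8j)}$ for all $l<j$.
\end{itemize}
The $N$ columns of $v$ are independent, so the complement of this event has probability $O(\eta^{N/(8j)})$.

On this event, fix $k$ as in the second condition. Where the product in \eqref{box} does not vanish, all the points $\theta^\epsilon$ lie in $\mathcal O$, and so does their convex hull. Writing $\Phi$ as an iterated integral over this hull and using \eqref{diag}, we find
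$$|\partial_{\theta_{j,k}}\Phi|\geq|\mathfrak a_k|\prod_{l<j}|v_{l,k}|-C'\eta\prod_{l<j}|v_l|\geq\sigma^{j-1}\big(\eta^{5/8}-C''\eta^{7/8}\big)\geq\sigma^j\ .$$
We now integrate by parts $N$ times in $\theta_{j,k}$. A derivative of $\beta$ or of the Gaussian density costs a factor $O(\sigma^{-1})$, and the derivatives of $\Phi$ are bounded. Each integration by parts therefore gains a factor $O(\lambda^{-1}\sigma^{-2j-1})=O(\sigma^2)$. So the inner expectation is $O(\eta^N)$ on our event, and the right-hand side of \eqref{box} is $O(\eta^{N/(8j)})$.
\end{proof}

\subsection{Choice of the perturbations}
Write $\zeta=\lambda(\zeta_1,\ldots,\zeta_d)$ with $\lambda:=|\zeta|$, which we may assume to be large. After relabelling the points, $|\zeta_1|\geq d^{-1/2}$. Let $\mathcal K\subset\cu_{x_1}$ be a compact neighbourhood of the projection of the support of $\chi$ on the first factor. By compactness, there is an integer $n$ such that
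\begin{equation}\label{unif}
\max_{|\tau|\leq n}|\zeta_1\cdot\Upsilon_\tau(x_1,p)|\gtrsim1\qquad\text{uniformly in }p\in\mathcal K\text{ and }\zeta\ .
\end{equation}

A \emph{pattern} is a triple $\pi=(j,a,g)$. It consists of an integer $j\leq n$, colours $a\in\{1,\ldots,q\}^j$, and functions $g_1,\ldots,g_j\in C_c^\infty((0,1)\times(-1,1))$ bounded by one. We set
$$S_\pi(p):=\sum_{\sT\in\mathbb T_j}m_\sT(g)\ \zeta_1\cdot\Upsilon_{\sT,a}(x_1,p)\ .$$
By Lemma \ref{lem:indep}, for each $j$ there are finitely many $g$ such that the vectors $(m_\sT(g))_\sT$ span $\R^{\mathbb T_j}$. Every coloured tree arises from some pair $(\sT,a)$. Together with \eqref{unif}, this provides a \emph{finite} set $\Pi$ of patterns such that
\begin{equation}\label{pattern}
\max_{\pi\in\Pi}|S_\pi(p)|\gtrsim1\qquad\text{uniformly in }p\in\mathcal K\text{ and }\zeta\ .
\end{equation}

Fix an arbitrary integer $N$. Let $R$ be the smallest scale such that $R^{11(2n+3)}\geq\lambda^{-1}$, and set
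$$\sigma:=R^{11}\ ,\qquad\eta:=R^c\ ,\qquad L:=\eta^{-1/(4n+4)}\ .$$
For $\pi=(j,a,g)\in\Pi$, $l\leq j$ and $k\leq N$, define $h_{\pi,l,k}:=\mathsf h_{\pi,l,k}\,\mathbf e_{a_l}$ by
$$\mathsf h_{\pi,l,k}(u,y):=R^{-2}\,g_l\Big(L^2\Big(\frac{u-t}{R^2}+\frac12\Big),\,L\Big(\frac{y-x_1}R-\frac kN\Big)\Big)\ .$$
Thus each pattern is reproduced $N$ times, at scale $R/L$, and the copies lie side by side at mutual distance at least $R/N$. For $R$ small, these functions satisfy the assumptions of Proposition \ref{prop:exp}.

\begin{lemma}\label{lem:diag}
Let $\psi(\theta):=\lambda^{-1}\zeta\cdot\bY^\theta$, and let $R$ be small. On the event of Proposition \ref{prop:exp}, if $p\in\mathcal K$, there is a pattern $\pi\in\Pi$ such that $\psi$ satisfies \eqref{diag} on the ball $|\theta|<R$, with respect to the variables $(\theta_{\pi,l,k})_{l,k}$.
\end{lemma}

\begin{proof}
Take a pattern that achieves the maximum in \eqref{pattern}. By \eqref{trees}, it suffices to evaluate
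$$I_\sT(\mathsf h_{\pi,1,k_1},\ldots,\mathsf h_{\pi,j,k_j})(t,x_i)\ .$$
If $i\neq1$, the root factor is a heat kernel at a time less than $R^2$ and at a distance of order one. This term is smaller than any power of $R$. If the $k_l$ are not all equal, some edge of $\sT$ joins two different copies. The corresponding heat kernel is evaluated at a time less than $(R/L)^2$ and at a distance at least $R/(2N)$. This term is smaller than any power of $1/L$, hence of $R$.

There remains the case where $i=1$ and all the $k_l$ equal $k$. The factors $R$ cancel by scaling. Rescaling further by $L$ produces a factor $L^{-3}$ for each vertex and a factor $L$ for each edge. We get
$$I_\sT(\mathsf h_{\pi,1,k},\ldots,\mathsf h_{\pi,j,k})(t,x_1)=L^{-2j-1}\Big(G\big(\tfrac12,\tfrac kN\big)\,m_\sT(g)+O(L^{-1})\Big)\ .$$
So \eqref{diag} holds with constants $\mathfrak a_k=L^{-2j-1}\big(G(\frac12,\frac kN)S_\pi(p)+O(L^{-1})\big)$. Since $L^{-2j-1}\geq L\,\eta^{1/2}$, we have $|\mathfrak a_k|\geq\eta^{1/2}$ for $R$ small.
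\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}
By \eqref{CM}, each $h_{\pi,l,k}$ has Cameron--Martin norm $O(R^{-10})$. Their number does not depend on $R$. Hence, for $R$ small, the operator
$$\mathrm{Id}-\sigma^2\sum h_{\pi,l,k}\otimes h_{\pi,l,k}$$
on the Cameron--Martin space has its spectrum in $[\frac12,1]$. We can therefore realise the noise as
$$\xi=\xi'+h_\theta\ ,$$
where $\theta$ has independent $\mathcal N(0,\sigma^2)$ entries and $\xi'$ is a centered Gaussian noise independent of $\theta$. The law of $\xi'$ differs from that of $\xi$ only through finitely many variances, each multiplied by a number in $[\frac12,1]$. So it has a density with respect to the law of $\xi$, bounded uniformly in $R$.

In particular, $\xi'$ satisfies the conclusion of Proposition \ref{prop:exp}, with $\nu=N+n+1$, with overwhelming probability. On this event, \eqref{shift} and Fubini's theorem give $\bY(\xi)=\bY^\theta(\xi')$ almost surely on $\{|\theta|\leq R\}$.

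Let $\varphi$ be a smooth function with compact support in the open unit ball, equal to one near the origin. Since $\sigma=R^{11}$, we have $\varphi(\theta/R)=1$ with overwhelming probability. Up to an error that is smaller than any power of $R$, it thus remains to bound
\begin{equation}\label{last}
\E_\theta\big[\beta(\theta)\,e^{i\lambda\psi(\theta)}\big]\ ,\qquad\beta(\theta):=\varphi(\theta/R)\,\chi(\bY^\theta)\ ,
\end{equation}
for a fixed $\xi'$ in the above event. The point $p$ is determined by $\xi'$.

If $p\notin\mathcal K$, then $\beta=0$ for $R$ small, because $|Y^\theta(t,x_1)-p|\lesssim R^c$. If $p\in\mathcal K$, take the pattern given by Lemma \ref{lem:diag}, and freeze the coordinates of $\theta$ that belong to the other patterns. Since $\lambda\geq\sigma^{-2n-3}$, Lemma \ref{lem:osc} applies to the remaining coordinates. It bounds \eqref{last} by a constant times $R^{cN/(n2^{n+2})}$.

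Now $R\lesssim\lambda^{-1/(11(2n+3))}$, and $n$ does not depend on $N$. As $N$ is arbitrary, the proposition is proved. \qed

\section{Moment bounds}\label{sec:global}

We now prove Proposition \ref{global}, in the setting (F). Recall that $\kappa=\frac12+4c$.

The idea is to use Lemma \ref{lem:short} only on time steps of length $r^2$, where $r^{-1}$ bounds the gradient of the solution. The second-order errors then add up to $O(r^{2\kappa-2})$, which is much smaller than $r^{-1}$. The first-order term has no such pathwise bound. We control it by chaining, using that solutions of the heat equation have very small metric entropy.

\subsection{A uniform Gaussian estimate}
For $\ell\in\{r,2r,4r,\ldots,\sqrt r\}$, a \emph{block of level $\ell$} is an interval $J=[i\ell^2,(i+1)\ell^2]\subset[0,T+1]$ with $i\geq1$ an integer. We write $J^-:=(i-1)\ell^2$. Let $\mathcal A_r$ be the set of functions $f$ such that $\|f\|_\infty\leq r^{-1}$ and $\osc_rf\leq1$. For $f\in\mathcal A_r$, set
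$$H_J^f(u,y):=F\big(y,P_{u-J^-}f(y)\big)\ ,\qquad u\in J\ .$$

\begin{lemma}\label{lem:gauss}
With overwhelming probability, for all blocks $J$ and all $f,\tilde f\in\mathcal A_r$,
\begin{align}
\big\|\cg_J[H_J^f]\big\|_\infty&\leq r^{3c/2}\,(|J|/r)^{1/2}\ ,\label{g1}\\
\big\|\cg_J[H_J^f-H_J^{\tilde f}]\big\|_\infty&\leq r^{3c/2}\,(|J|/r)^{1/2}\,\big(\|f-\tilde f\|_\infty+r\big)\ .\label{g2}
\end{align}
\end{lemma}

\begin{proof}
We prove \eqref{g2}; the proof of \eqref{g1} is the same with $b=1$ below. We may assume that $\Lambda\leq r^{-1}$. By a union bound over polynomially many cases, we may fix $J$, of level $\ell$, and consider only the pairs such that $\|f-\tilde f\|_\infty+r\in[b/2,b]$, for a given $b\geq r$. Set $H:=H_J^f-H_J^{\tilde f}$.

\smallskip

\noindent
\textbf{A single function.} On $J$, the functions $f$ and $\tilde f$ have been smoothed for a time at least $\ell^2\geq r^2$. Since $\osc_rf\leq1$, the function $P_{u-J^-}f$ has space derivative $O(r^{-1})$ and time derivative $O(r^{-2})$, and likewise for $\tilde f$. It follows that
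$$|H|+r|\partial_yH|+r^2|\partial_uH|\lesssim b\ ,\qquad\|H\|_{C^2}\lesssim r^{-4}\ .$$
By Lemma \ref{lem:var}, for fixed $x,f,\tilde f$, the variable $\cg_J[H](x)$ is a centered Gaussian vector with standard deviation
$$\lesssim b\,\ell^\kappa(\ell/r)^{1/2}=b\,\ell^{4c}\,(|J|/r)^{1/2}\leq b\,r^{2c}\,(|J|/r)^{1/2}\ .$$
So it exceeds $\frac14b\,r^{3c/2}(|J|/r)^{1/2}$ with probability $O(\exp(-C^{-1}r^{-c}))$.

\smallskip

\noindent
\textbf{Reduction to a net.} The right-hand side of \eqref{g2} is at least $r^3$. By Lemma \ref{lem:path}, it is thus enough to consider points $x$ within distance one of $\compac$, on a grid of mesh $r^{20}$.

Fix such a point and let $\varepsilon:=c/8$. By Lemma \ref{lem:path} again, $\cg_J[H](x)$ changes by $O(r^4)$ if we replace $(f,\tilde f)$ with another pair whose heat flows are $r^{30}$-close in $C^2$ on the box
$$J\times[x-2\ell r^{-\varepsilon},x+2\ell r^{-\varepsilon}]\ .$$
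After parabolic rescaling by $\ell$, the derivatives of order $k$ of these heat flows are bounded by $C_kr^{-1}$. Cut the rescaled box into $O(r^{-3\varepsilon})$ squares of side $r^\varepsilon$. On each square, a Taylor polynomial of some fixed degree, depending on $\varepsilon$, approximates the heat flow to the required precision. Rounding the coefficients of these polynomials, we obtain a net whose cardinality has logarithm $O(r^{-3\varepsilon}\log(1/r))$. We can choose its elements among the pairs under consideration.

Since $3\varepsilon<c$, a union bound over the net and the grid completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{global}}
We work on the event where $\Lambda\leq r^{-c/2}$ and the conclusion of Lemma \ref{lem:gauss} holds. It has overwhelming probability. The rest of the argument is deterministic, and $r$ is assumed small. Multiples of $r^2$ are called \emph{grid times}. We show, by induction on the grid time $t\leq T$, that $Y$ exists up to time $t$ and that
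\begin{equation}\label{ind}
\|Y(t)-P_{t-s}Y(s)\|_\infty\leq r^c\Big(\frac{t-s}r\Big)^{1/2}\qquad\text{for all grid times }s\in[0,t]\text{ with }t-s\leq2r\ .
\end{equation}

\smallskip

\noindent
\textbf{Consequences of \eqref{ind}.} Suppose that \eqref{ind} holds up to time $t\geq r$. Cutting $[0,t]$ into steps of length $r$, starting from $t$, we can write
$$Y(t)=P_t\Psi+\sum_{0\leq k\leq t/r}P_{kr}E_k\ ,\qquad\|E_k\|_\infty\leq r^c\ .$$
Since $\osc_rP_ug\lesssim\|g\|_\infty\min(1,r/\sqrt u)$, this gives
\begin{equation}\label{conseq}
\|Y(t)\|_\infty\lesssim r^{c-1}\ ,\qquad\osc_rY(t)\lesssim r^{1/2}+r^c\Big(1+\sum_{1\leq k\leq T/r}\sqrt{r/k}\Big)\lesssim r^c\ .
\end{equation}
In particular $Y(t)\in\mathcal A_r$. By Lemma \ref{lem:short}$(i)$, the solution extends to $[t,t+r^2]$ and satisfies the same bounds there. So \eqref{ind} implies \eqref{apriori}.

\smallskip

\noindent
\textbf{Initial times.} Take $M:=2\|\Psi\|_\infty+2$ in Lemma \ref{lem:short}$(i)$. It shows that $Y$ exists on $[0,5r]$, where it is bounded by $\|\Psi\|_\infty+1$. For $t\leq4r$ and $t-s\geq r^2$, the same lemma bounds the left-hand side of \eqref{ind} by a constant times
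$$\Lambda(t-s)^{\kappa/2}\leq\Lambda\,r^{4c}\Big(\frac{t-s}r\Big)^{1/2}\ .$$
Hence \eqref{ind} holds for $t\leq4r$.

\smallskip

\noindent
\textbf{Induction step.} Let $t>4r$, and assume \eqref{ind} at all earlier grid times. Fix $s$ as in \eqref{ind}. For a block $J\subset[s,t]$ we have $r\leq J^-<t$, so that $Y(J^-)\in\mathcal A_r$. We set $H_J:=H_J^{Y(J^-)}$.

On a block $J=[u,u+r^2]$ of level $r$, we apply Lemma \ref{lem:short}$(ii)$ with $f=Y(u)$ and $\tilde f=P_{r^2}Y(J^-)$. Here $\varrho\leq r^{1/2+3c}$, and $\|f-\tilde f\|_\infty\leq r^{1/2+c}$ by \eqref{ind}. Therefore
$$Y(u+r^2)=P_{r^2}Y(u)+\cg_J[H_J]+O(r^{1+4c})\ .$$
Summing over the blocks of level $r$ contained in $[s,t]$, we get
\begin{equation}\label{euler}
Y(t)-P_{t-s}Y(s)=\sum_JP_{t-\sup J}\,\cg_J[H_J]+O\Big(r^{4c}\,\frac{t-s}r\Big)\ .
\end{equation}

Next, let $J$ be a block of level $\ell$ contained in a block $J'\subset[s,t]$ of level $2\ell$. On $J$, the function $H_{J'}$ equals $H_J^{\tilde f}$ with $\tilde f:=P_{J^--J'^-}Y(J'^-)\in\mathcal A_r$. We have $J^--J'^-\leq6\ell^2\leq2r$, so \eqref{ind} gives $\|Y(J^-)-\tilde f\|_\infty\leq3r^c\ell/\sqrt r$. By \eqref{g2},
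\begin{equation}\label{chain}
\big\|\cg_J[H_J-H_{J'}]\big\|_\infty\lesssim r^{5c/2}\,|J|/r\ .
\end{equation}

Split $[s,t]$ into its maximal blocks $I$. There are at most six of each level. On each $I$ we telescope from level $r$ up to the level of $I$. By \eqref{chain}, each of the $O(\log(1/r))$ intermediate levels contributes $O(r^{5c/2}|I|/r)$. The last term is $\cg_I[H_I]$, which is bounded by \eqref{g1}. So the blocks of level $r$ inside $I$ contribute to \eqref{euler} at most a constant times
$$r^{3c/2}(|I|/r)^{1/2}+r^{5c/2}\log(1/r)\,|I|/r\ \lesssim\ r^{3c/2}(|I|/r)^{1/2}\ .$$
The sum over $I$ is dominated by a geometric series, and we obtain
$$\|Y(t)-P_{t-s}Y(s)\|_\infty\lesssim r^{3c/2}\Big(\frac{t-s}r\Big)^{1/2}\ .$$
The constant depends neither on $t$ nor on $r$. For $r$ small this is \eqref{ind}, which closes the induction. \qed

\appendix
\section{Two estimates on the stochastic convolution}\label{app}

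We work in the setting (F). Let $J$ be a block of level $\ell$, and let $H$ be a $C^2$ function on $J\times\R$ that vanishes outside $J\times\compac$.

\begin{lemma}\label{lem:path}
One has $\|\cg_J[H]\|_{C^{1/2}}\lesssim\Lambda\|H\|_{C^2}$. Moreover, for all $\varepsilon,A>0$, if $H(u,y)=0$ whenever $|y-x|\leq\ell r^{-\varepsilon}$, then
$$|\cg_J[H](x)|\lesssim r^A\Lambda\|H\|_{C^2}\ .$$
\end{lemma}

\begin{proof}
The noise has parabolic regularity $\alpha>-\frac32$, with local norm at most $\Lambda$. Multiplication by a $C^2$ function and by the indicator of a time interval are bounded operations at this regularity. The first bound then follows from the Schauder estimate. For the second one, the heat kernel is only evaluated at times at most $\ell^2$ and at distances at least $\ell r^{-\varepsilon}$. There it is $O(r^A)$ for every $A$, together with its derivatives.
\end{proof}

\begin{lemma}\label{lem:var}
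If $H$ is deterministic and $|H|+r|\partial_yH|+r^2|\partial_uH|\leq1$, then for every $x$ the variable $\cg_J[H](x)$ is a centered Gaussian vector with standard deviation $O\big(\ell^\kappa(\ell/r)^{1/2}\big)$.
\end{lemma}

\begin{proof}
We argue componentwise. By approximation with $\xi^n$, the variable in question is the Wiener integral of $\1_J\,G(\sup J-\cdot,x-\cdot)H$. The variance of the Wiener integral of a function $g$ is a multiple of
$$\|g\|_{\mathcal H}^2:=\int|\hat g(\omega)|^2\,|\omega_0|^{1-2H_1}|\omega_1|^{1-2H_2}\,d\omega\ .$$

Suppose first that $g$ is supported in a box of unit size and has the form $\1_{J'}g_0$, where $J'$ is a time interval and $|g_0|\leq1$. Assume that $g_0$ has Lipschitz constant $M\geq1$ for the parabolic distance. If an index $H_i$ is at least $\frac12$, the corresponding weight is locally integrable and bounded at infinity. Since $g$ has bounded support, this weight can be replaced by one. At most one index is smaller than $\frac12$, and $H_1>\frac14$. Hence
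$$\|g\|_{\mathcal H}^2\lesssim\int|\hat g(\omega)|^2\big(1+|\omega_0|^{1/2}+|\omega_1|\big)\,d\omega\lesssim1+\int\|g(\cdot+z)-g\|_{L^2}^2\,\frac{dz}{|z|^4}\lesssim M\ ,$$
where we used $\|g(\cdot+z)-g\|_{L^2}\lesssim\min(1,M|z|)$. By scaling, the same kind of function on a parabolic box of size $\rho$, with Lipschitz constant $M/\rho$, satisfies $\|g\|_{\mathcal H}\lesssim\rho^{2H_1+H_2}M^{1/2}$.

Now split $J$ into the slices $\rho^2<\sup J-u\leq4\rho^2$, for $\rho=\ell/2,\ell/4,\ldots$ Split each slice by a smooth partition of unity in space, at scale $\rho$. The $k$-th piece has amplitude $O(\rho^{-1}e^{-|k|})$, and we can take $M=1+\rho/r$ for it. Since $2H_1+H_2-1>\kappa$, the total norm is at most a constant times
$$\sum_\rho\rho^{\kappa}\,(1+\rho/r)^{1/2}\lesssim\ell^\kappa(\ell/r)^{1/2}\ .\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} V. Bally and E. Pardoux. Malliavin calculus for white noise driven parabolic SPDEs. \emph{Potential Anal.} 9 (1998).

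\bibitem{Bir} B. J. Birch. Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A} 265 (1962).

\bibitem{BCCH} Y. Bruned, A. Chandra, I. Chevyrev and M. Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{But} J. C. Butcher. An algebraic theory of integration methods. \emph{Math. Comp.} 26 (1972).

\bibitem{CFG} G. Cannizzaro, P. K. Friz and P. Gassiat. Malliavin calculus for regularity structures: the case of gPAM. \emph{J. Funct. Anal.} 272 (2017).

\bibitem{CF} T. Cass and P. Friz. Densities for rough differential equations under H\"ormander's condition. \emph{Ann. of Math.} 171 (2010).

\bibitem{CHLT} T. Cass, M. Hairer, C. Litterer and S. Tindel. Smoothness of the density for solutions to Gaussian rough differential equations. \emph{Ann. Probab.} 43 (2015).

\bibitem{CFW} A. Chandra, G. L. Feltes and H. Weber. A priori bounds for the generalised parabolic Anderson model. arXiv:2402.05544.

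\bibitem{CHN} L. Chen, Y. Hu and D. Nualart. Regularity and strict positivity of densities for the nonlinear stochastic heat equation. \emph{Mem. Amer. Math. Soc.} 273 (2021).

\bibitem{CQ} L. Coutin and Z. Qian. Stochastic analysis, rough path analysis and fractional Brownian motions. \emph{Probab. Theory Related Fields} 122 (2002).

\bibitem{DKN} R. C. Dalang, D. Khoshnevisan and E. Nualart. Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise. \emph{Probab. Theory Related Fields} 144 (2009).

\bibitem{DR} A. Debussche and M. Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} 158 (2014).

\bibitem{De1} A. Deya. On a modelled rough heat equation. \emph{Probab. Theory Related Fields} 166 (2016).

\bibitem{De2} A. Deya. Construction and Skorohod representation of a fractional $K$-rough path. \emph{Electron. J. Probab.} 22 (2017). Statements are numbered as in the arXiv version of July 2016.

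\bibitem{ES} S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem{FP} N. Fournier and J. Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} 16 (2010).

\bibitem{GL} P. Gassiat and C. Labb\'e. Existence of densities for the dynamic $\Phi^4_3$ model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem{GH} A. Gerasimovi\v cs and M. Hairer. H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.} 24 (2019).

\bibitem{Gub} M. Gubinelli. Ramification of rough paths. \emph{J. Differential Equations} 248 (2010).

\bibitem{Hai} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem{HM} M. Hairer and J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.} 16 (2011).

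\bibitem{MP} J. C. Mattingly and E. Pardoux. Malliavin calculus for the stochastic 2D Navier--Stokes equation. \emph{Comm. Pure Appl. Math.} 59 (2006).

\bibitem{NS} D. Nualart and M. Sanz. Malliavin calculus for two-parameter Wiener functionals. \emph{Z. Wahrsch. Verw. Gebiete} 70 (1985).

\bibitem{ENu} E. Nualart. On the density of systems of non-linear spatially homogeneous SPDEs. \emph{Stochastics} 85 (2013).

\bibitem{Sch} P. Sch\"onbauer. Malliavin calculus and densities for singular stochastic partial differential equations. \emph{Probab. Theory Related Fields} 186 (2023).

\bibitem{Wal} J. B. Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer (1986).

\end{thebibliography}

\end{document}
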